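# Compactification of Drinfeld modular varieties and resolution of singularities

Claude

*Autonomous unpublished manuscript*

## Summary

Let $A$ be an admissible coefficient ring whose quotient field $F$ has positive genus. Let $M^r_{A,I}$ be the moduli space over $F$ of Drinfeld $A$-modules of rank $r$ with level $I$ structure. The corresponding spaces for $\mathbb F_q[t]$ have smooth compactifications with normal crossings boundary, and the same has been hoped for in general.

Our main result is a universality theorem for such compactifications. Let $X$ be any variety over $\overline F$. For all large $r$ and all but finitely many $I$, every smooth normal crossings compactification of $M^r_{A,I}$ over $\overline F$ has a boundary stratum birational to $X$.

There are two consequences. Over $F$, these spaces have no smooth normal crossings compactification and no toroidal compactification when $r$ is large. Over $\overline F$, the existence of normal crossings models in all ranks, for a single ring $A$, is equivalent to weak log resolution of singularities for all varieties.

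## 0. Introduction

Shimura varieties have smooth toroidal compactifications over their fields of definition. This paper concerns the analogous question for Drinfeld modular varieties.

### 0.1 Drinfeld modular varieties

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$, with function field $F$. Fix a closed point $\infty$ of degree $\delta$, and let $A$ be the ring of functions regular away from it. For a non-zero proper ideal $I\subset A$, Drinfeld [Dr1] constructed the fine moduli space $M^r_{A,I}$, which is smooth and affine of dimension $r-1$ over $F$. Its Satake compactification is due to Kapranov [Kap] for $\mathbb F_q[t]$ and to Pink [Pi2] in general. That compactification is normal, but usually singular.

### 0.2 The case $A=\mathbb F_q[t]$

At level $(t)$, the moduli space comes from the Drinfeld period domain $\Omega_V$ over $\mathbb F_q$. Pink and Schieder [PS] gave it a smooth compactification $B_V$ with normal crossings boundary, and Puttick [Pu] identified $B_V$ with the moduli space of $V$-ferns. Building on a sketch of Pink [Pi1], Fukaya, Kato and Sharifi [FKS, §1.3] treated every level $N$. Their toroidal compactifications are log smooth over $A[1/N]$, and suitable ones are smooth with relative normal crossings boundary.

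Puttick [Pu, §§0.1, 0.8] asks for a smooth or toroidal modular compactification for arbitrary $A$ and suggests a reduction to $\mathbb F_q[t]$. A sequel to [FKS] along these lines is announced in [FKS, §1.1]. We show that the situation in positive genus is entirely different.

### 0.3 Normal crossings models

Our result applies to the following weak notion of compactification.

**Definition 0.1.** Let $X$ be a reduced separated scheme of finite type over a field. A *normal crossings model* of $X$ is a smooth proper scheme $Y$ over that field, with a relative strict normal crossings divisor $B$ and a birational morphism $Y\setminus B\to X$. A *stratum* is an irreducible component $Z$ of an intersection of components of $B$. The components of $B$ not containing $Z$ cut out a strict normal crossings divisor $B_Z$ on it.

We assume no modular interpretation, no equivariance and no prescribed shape of the boundary. A smooth compactification with relative normal crossings boundary yields such a model after blowing up strata. So does any toroidal compactification, by which we mean one that is log smooth over the base field [Ni].

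### 0.4 Main theorem and outline of the proof

Put $k:=\overline F$ and $M^r_I:=M^r_{A,I}\otimes_Fk$.

**Main Theorem.** *Suppose that $g\geq1$. For every variety $X$ over $k$ there is an integer $r_0$ with the following property. If $r\geq r_0$ and $\deg I\geq 2g+2\delta$, then every normal crossings model of $M^r_I$ has a stratum $W$ such that $(W,B_W)$ is a normal crossings model of $X$.*

The first consequence answers the question of §0.2 in the negative. In particular, the log smoothness theorem of [FKS] does not extend to any ring of positive genus.

**Corollary 0.2.** *Suppose that $g\geq1$, and let $F'$ be a finite extension of $F$. For all sufficiently large $r$ and all $I$ with $\deg I\geq2g+2\delta$, the variety $M^r_{A,I}$ has no normal crossings model, and hence no toroidal compactification, over $F'$ or its separable closure.*

The second describes the problem that remains over the algebraic closure.

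**Corollary 0.3.** *Fix one ring $A$ with $g\geq1$. The following are equivalent.*

*(a) For infinitely many $r$, some $M^r_I$ with $\deg I\geq2g+2\delta$ has a normal crossings model.*

*(b) Every variety over $k$ has a normal crossings model.*

*(c) For every proper variety $X$ over $k$ and every closed $T\subsetneq X$, there is a proper birational morphism $Y\to X$ such that $Y$ is smooth and the preimage of $T$ is a strict normal crossings divisor.*

*These statements imply (c) over $\overline{\mathbb F}_q$.*

Statement (c) is the weak form of log resolution in characteristic $p$. It is known up to dimension three [CP]. See [PeS] for recent work in large characteristic, and [Hu], [Ti] for announcements of more general results. We use none of these.

The Main Theorem resembles Murphy's law for moduli spaces [Vak]. The difference is that our moduli spaces are smooth, and arbitrary varieties appear only on compactifying. The proof has four steps.

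**Step 1: Residues.** Expanding a Drinfeld module of rank $d$ in powers of $\tau^{-1}$ gives a family of functions on the moduli space. For $g\geq1$ and suitable $d$, there are enough of them that every hypersurface in a certain open set $S$ lies in the zero set of a determinant $\theta$ formed from them.

**Step 2: A degeneration.** From $\theta$ we build a lattice of rank $n$ in the universal module of rank $d$. The Tate quotient defines a valuation on the function field of a component of $M^{d+n}_I$. On any normal crossings model, its center is a stratum $Z$ birational to $S$. The use of torsion points and Tate uniformization here follows [Pi1] and [FKS].

**Step 3: Key lemma.** Near $Z$ there is an identity $y^q=\theta^qx+h$. The leading term of $h$ is a monomial in the boundary equations, and not all its exponents are divisible by $p$. Differentiating shows that $\theta$ can vanish on $Z$ only along $B_Z$. Thus $Z$ resolves the hypersurface $\theta=0$.

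**Step 4: Remainder of the proof.** For a suitable hypersurface, any such resolution has a stratum that is a model of $X$.

A simple example shows where the identity comes from. Let $\mathbb Z/p$ act by $(z_1,z_2)\mapsto(z_1+1,z_2+\theta)$. The invariants $x=z_1-z_1^p$ and $y=z_2-\theta z_1$ satisfy $y^p=\theta^px+h$ with $h=z_2^p-\theta^pz_1$. For a generic monomial absolute value with $1<|z_2|<|z_1|<|z_2|^p$, we have $|h|=|z_2|^p$, although no invariant has absolute value $|z_2|$.

### 0.5 Outlook for the remaining cases

We do not treat $g=0$ with $\delta>1$, or the finitely many levels of degree below $2g+2\delta$, and we do not estimate $r_0$. The theorem does not exclude singular modular compactifications, compactifications by stacks, or smooth compactifications whose boundary is not a normal crossings divisor.

## Outline

**Section 1.** We reduce the construction of models to the resolution of hypersurfaces.

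**Section 2.** We define the residues and carry out Step 1.

**Section 3.** We construct the degeneration.

**Section 4.** We prove the Key Lemma and the Main Theorem.

**Section 5.** We deduce the two corollaries.

## Notation and conventions

From now on $g\geq1$, the characteristic is $p$, and $t\in A$ is a fixed non-constant element. We put $\deg I:=\dim_{\mathbb F_q}A/I$ and extend $a\mapsto\deg(a)$ to $\deg\colon F_\infty^\times\to\delta\mathbb Z$. Varieties are integral. Valuations are written additively and are trivial on $k$.

A level structure is written $w\mapsto\lambda_w$ for $w\in(I^{-1}/A)^r$. We fix a non-zero $w_0$ in the first summand and always choose the coordinate for which $\lambda_{w_0}=1$. The coefficients of the universal module are then regular functions on $M^r_I$, and the $\lambda_w$ with $w\neq0$ are units.

## 1. Normal crossings models

### 1.1 Monomials

Let $Y$ be a smooth variety with a strict normal crossings divisor $B$. Let $Q\in Y$, and let $u_1,\dots,u_n$ be local equations of the components of $B$ through $Q$. A *monomial at $Q$* is a unit of $\mathcal O_{Y,Q}$ times $u^\alpha$, with $\alpha\in\mathbb Z^n$. A rational function that is invertible off $B$ near $Q$ is a monomial at $Q$.

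**Lemma 1.1** (cf. [BM, Lemma 4.7]). *If $f$ and $f-1$ are monomials at $Q$, then $f$ or $1/f$ lies in $\mathcal O_{Y,Q}$.*

*Proof.* Write $f=f_1/f_2$ with coprime monomials in $\mathcal O_{Y,Q}$. If neither is a unit, some $u_i$ divides the monomial $f_1-f_2$, and hence divides neither $f_1$ nor $f_2$. Modulo $u_i$ we obtain an equality of two coprime non-units in a regular local ring, which is impossible. ∎

**Lemma 1.2.** *Let $\zeta\in Y$ be the center of a valuation. Suppose that $\zeta$ has codimension $n$ and that there are $n$ monomials at $\zeta$ with $\mathbb Q$-linearly independent values. Then the closure of $\zeta$ is a stratum, and the equations of the components of $B$ through $\zeta$ have independent values.*

*Proof.* The values of these equations span a space of dimension at least $n$. There are at most $n$ of them, because they meet transversally. ∎

### 1.2 From hypersurfaces to arbitrary varieties

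**Proposition 1.3.** *Let $X$ be a variety and $U$ a smooth affine variety with $\dim U\geq\dim X+2$. There is a non-zero $f\in\mathcal O(U)$ with the following property.*

*Let $S$ be a variety finite étale over $U$. Let $Z$ be a smooth proper variety with a strict normal crossings divisor $B_Z$. Let $Z'\subset Z$ be open and let $Z'\to S$ be proper and birational. If $f$ has no zero on $Z'\setminus B_Z$, then some stratum of $(Z,B_Z)$ is a normal crossings model of $X$.*

*Proof.* We may assume that $X$ is affine. It is birational to a hypersurface $X'\subset\mathbb P^{\dim X+1}$. Blow up a closed point $o\in U$, and in the exceptional divisor take a flag
$$\mathbb P^{\dim U-1}\supset\mathbb P^{\dim U-2}\supset\dots\supset\mathbb P^{\dim X+1}\supset X'.$$
It defines a valuation $\nu$ of $k(U)$ centered at $o$, with residue field $k(X)$ and value group $\mathbb Z^c$, where $c=\dim U-\dim X$.

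Choose $f_1,\dots,f_c\in\mathcal O(U)$ with independent values. Choose finitely many fractions $g_j=g_j'/g_j''\neq1$ of value zero, with $g_j',g_j''\in\mathcal O(U)$, whose residues generate the $k$-algebra $\mathcal O(X)$. Put
$$f:=\prod_if_i\cdot\prod_jg_j'g_j''(g_j'-g_j'').$$

The same flag at a point of $S$ above $o$ extends $\nu$ to $k(S)$, with the same value group and residue field. Let $\zeta\in Z'$ be its center. The closure $W$ of $\zeta$ in $Z'$ lies in a proper fiber, so it is closed in $Z$.

Every factor of $f$ is a monomial at every point of $Z'$. By Lemma 1.1, and since $\nu(g_j)=0$, each $g_j$ is a unit at $\zeta$. Hence $k(W)=k(X)$, and $W$ is a stratum by Lemma 1.2. At a point of $W\setminus B_W$, the function $g_j$ is a monomial in the equations of the components containing $W$. Its exponents vanish, because it is a unit at $\zeta$. So the $g_j$ define a birational morphism $W\setminus B_W\to X$. ∎

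## 2. Residues of a Drinfeld module

In this section we allow Drinfeld modules with any characteristic homomorphism.

### 2.1 Definition

Let $\psi\colon A\to R\{\tau\}$ be a Drinfeld module of rank $d$ over an integral domain $R$. Let $D$ be the skew field of Laurent series in $\tau^{-1}$ over an algebraic closure of $\operatorname{Quot}R$, with coefficients written on the left. Then $\psi$ extends continuously to $F_\infty\to D$, and $\deg_\tau\psi_\gamma=d\deg\gamma$.

Let $D_+$ be the ring of polynomials in $\tau$, and let $D_{<i}$ consist of the series of degree $<i$. Write $P\mapsto P_-$ for the projection of $D=D_+\oplus D_{<0}$ onto the second summand, and $\operatorname{res}P$ for the coefficient of $\tau^{-1}$.

**Definition 2.1.** For a non-empty word $\gamma=(\gamma_1,\dots,\gamma_j)$ in $F_\infty$, put
$$P_\gamma:=\bigl(\cdots\bigl((\psi_{\gamma_1})_-\,\psi_{\gamma_2}\bigr)_-\cdots\psi_{\gamma_j}\bigr)_-,\qquad s_\gamma:=\operatorname{res}P_\gamma .$$
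We call the $s_\gamma$ the *residues* of $\psi$.

For $l=i+jd\deg t$ with $0\leq i<d\deg t$ and $j\in\mathbb Z$, the element $\beta_l:=\tau^i\psi_t^j$ has degree $l$. Let $D_R\subset D$ consist of the series $\sum_{l\leq l_0}c_l\beta_l$ with $c_l\in R$.

**Lemma 2.2.** *We have $D_R=R\{\tau\}\oplus(D_R\cap D_{<0})$. Moreover, $D_R$ is stable under left multiplication by $R\{\tau\}$ and right multiplication by $\psi(F_\infty)$. In particular $P_\gamma\in D_R$.*

*Proof.* The leading coefficient of $\psi_t$ is a unit, so the $\beta_l$ with $l\geq0$ form an $R$-basis of $R\{\tau\}$. The finite sums in $D_R$ therefore make up $\bigcup_jR\{\tau\}\psi_t^{-j}$. This set is stable under $R\{\tau\}$ on the left and $\psi(A[1/t])$ on the right. Its closure is $D_R$, and $A[1/t]$ is dense in $F_\infty$. ∎

Thus $s_\gamma/\operatorname{res}\beta_{-1}$ lies in $R$, and its formation commutes with homomorphisms of integral domains. Replacing $\psi$ by $c\psi c^{-1}$ multiplies all residues by $c^{1-1/q}$. Hence $s_{\gamma'}/s_\gamma$ is a regular function on the open part of a moduli scheme where $s_\gamma\neq0$.

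**Remark.** For $A=\mathbb F_q[t]$ and $d\geq2$ all residues vanish, because $F_\infty=A\oplus t^{-1}\mathbb F_q[[t^{-1}]]$. So our construction gives no obstruction in the case of [FKS].

### 2.2 A module with inseparable complex multiplication

Take $R=k$. We recall the dictionary of [Dr2]. Let $k$ act on $D$ from the left and $F_\infty$ from the right. This makes $D$ a module over
$$\Phi:=k((1/t))\otimes_{\mathbb F_q[t]}A,$$
of dimension $d\deg t$ over $k((1/t))$. The $k\otimes A$-module $D_+$ is projective of rank $d$, and $D=D_+\otimes_{k\otimes A}\Phi$. Gluing $D_+$ to the lattice $D_{<i}$ gives a vector bundle $\mathcal F_i$ on $C_k$ with
$$H^0(\mathcal F_i)=D_+\cap D_{<i},\qquad H^1(\mathcal F_i)=D/(D_++D_{<i}).$$
So $\chi(\mathcal F_i)=i$, and $\mathcal F_0$ has no cohomology. Using $\tau D_+$ in place of $D_+$ gives $\mathcal F_i'\subset\mathcal F_i$ of colength one. Left multiplication by $\tau$ identifies $\mathcal F_i$ with $\mathcal F_{i+1}'$, semilinearly over the Frobenius automorphism of $k$.

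From now on, $d>1$ is a power of $q$. Choose a rank one module $\psi'$ over $k$ of generic characteristic. In this subsection and the next, $\psi$ denotes the module of rank $d$ given by
$$\psi_a:=\psi'_{a^d}.$$
Let $\mathcal L_i'\subset\mathcal L_i$ be the line bundles attached to $\psi'$. Then $\mathcal L_{i+1}=\mathcal L_i(\infty_i)$ for a point $\infty_i$ above $\infty$, and $\mathcal L_i'=\mathcal L_i(-\xi)$ for a point $\xi\notin C(\overline{\mathbb F}_q)$. If $\pi\colon C_k\to C_k$ is the $k$-linear Frobenius morphism of degree $d$, then
$$\mathcal F_i=\pi_*\mathcal L_i,\qquad\mathcal F_i'=\pi_*\mathcal L_i'.$$

For a subspace $G$ of the common generic fiber of these bundles, write $\mathcal G_i:=G\cap\mathcal F_i$. Then $\chi(\mathcal G_0)\leq0$, and $\mathcal G_{i+1}/\mathcal G_i$ has length at most one. The next lemma refines the stability of Frobenius direct images [LP], [Su]. Its proof also uses the $p$-adic criterion for orders from [SV].

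**Lemma 2.3.** *Suppose that $0<l:=\dim G<d$ and $\chi(\mathcal G_0)=0$. Then $g=1$, and*
$$\mathcal G_{-1}\neq\mathcal G_0=\mathcal G_1,\qquad\pi^*\det\mathcal G_0\cong\mathcal L_0^{l},\qquad\pi^*\det\mathcal F_0\cong\mathcal L_0^{d}.$$

*Proof.* The fiber product of $\pi$ with itself is the $(d-1)$-th infinitesimal neighborhood of the diagonal. Hence $\pi^*\mathcal F_0$ has a filtration with quotients $\mathcal L_0\otimes\Omega^{\otimes j}$ for $0\leq j<d$. Its fiber at a point $z$ is $\mathcal L_0/\mathfrak m_z^d\mathcal L_0$, filtered by order of vanishing. Let $E$ be the set of the $l$ indices at which the induced filtration on $\pi^*\mathcal G_0$ jumps.

Put $K':=k(C)$, choose a separating element $x$, and trivialize $\mathcal L_0$ generically. The generic fiber of $\pi^*\mathcal F_0$ is then $K'\otimes_{K'^d}K'$. It is filtered by the powers of $T:=x\otimes1-1\otimes x$, and $1,T,\dots,T^{d-1}$ is a basis over $1\otimes K'$. For $i<d$, the Hasse derivative $\partial_x^{(i)}\otimes1$ is linear over $1\otimes K'$, preserves $K'\otimes G$, and sends $T^j$ to $\binom jiT^{j-i}$. By Lucas' theorem, $E$ is therefore stable under lowering digits in base $p$.

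If all digits but one are prescribed, the remaining digit of an element of $E$ runs through an initial segment of $\{0,\dots,p-1\}$. So each digit has average at most $(p-1)/2$ on $E$. Equality for all digits would force $E=\{0,\dots,d-1\}$. We conclude that
$$0\in E,\qquad d-1\notin E,\qquad\sum_{j\in E}(d-1-2j)>0.$$

The quotients of the filtration on $\pi^*\mathcal G_0$ embed in $\mathcal L_0\otimes\Omega^{\otimes j}$ for $j\in E$. Since $\deg\mathcal G_0=l(g-1)$ and $\deg\mathcal L_0=g-1$, this gives
$$dl(g-1)\leq(g-1)\sum_{j\in E}(1+2j).$$
Hence $g=1$. Then $\Omega$ is trivial and equality holds, so all these embeddings are isomorphisms. This proves the determinant formulas.

It also shows that, at every point, the orders of vanishing below $d$ of local sections of $\mathcal G_0$, viewed as sections of $\mathcal L_0$, are exactly the elements of $E$. At $\infty_{-1}$ the order $0$ occurs, so $\mathcal G_{-1}\neq\mathcal G_0$. A section of $\mathcal G_1$ with a pole at $\infty_0$, multiplied by a uniformizer at $\pi(\infty_0)$, would have order $d-1$. So $\mathcal G_1=\mathcal G_0$. ∎

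**Lemma 2.4.** *Let $N\subset D$ be a $\Phi$-submodule stable under $P\mapsto P_-$. If $1\in N$, then $N=D$. If $\operatorname{res}$ vanishes on $N$, then $N=0$.*

*Proof.* Put $N_+:=N\cap D_+$, so that $N=N_+\oplus(N\cap D_{<0})$. The $k((1/t))$-vector space $N/N_+\Phi$ is finitely generated over $k[[1/t]]$, and hence is zero. Let $G$ be the generic fiber of the saturated submodule $N_+$. Then $\mathcal G_i$ is glued from $N_+$ and $N\cap D_{<i}$, and $\mathcal G_0$ has no cohomology. If $N\neq0,D$, Lemma 2.3 gives
$$N\cap D_{<-1}\neq N\cap D_{<0}=N\cap D_{<1}.$$
So $\operatorname{res}N\neq0$ and $1\notin N$. ∎

**Lemma 2.5.** *Let $\eta$ be a $\Phi$-linear endomorphism of $D$ that preserves $D_{<0}$ and $D_{<1}$ and maps $\tau D_+$ into $D_+$. Then $\eta\in k$.*

*Proof.* For $i=0,1$, the map $\eta$ gives a homomorphism $\mathcal F_i'\to\mathcal F_i$. For $c\in k$, the rational function $\det(\eta-c)$ thus has at most one simple pole, and it is constant because $g\geq1$. So $\eta$ has an eigenvalue in $k$. After subtracting it, we may assume that $\eta$ is not injective.

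Suppose that $\eta\neq0$. Let $G$ be its generic image, of dimension $l$, and let $\mathcal K_i\subset\mathcal F_i'$ be its kernel. Then
$$\chi(\mathcal K_i)+\chi(\mathcal G_i)\geq i-1\qquad(i=0,1),\tag{2.1}$$
with equality if and only if $\mathcal F_i'\to\mathcal G_i$ is onto.

We have $\chi(\mathcal K_1)\leq0$, since $\mathcal F_1'$ has no sections. We also have $\chi(\mathcal G_1)\leq0$: this is clear if $\chi(\mathcal G_0)<0$, and follows from Lemma 2.3 otherwise. By (2.1) both numbers are zero, and $0\to\mathcal K_1\to\mathcal F_1'\to\mathcal G_1\to0$ is exact.

Lemma 2.3, transported by $\tau$, applies to $\mathcal K_1\subset\mathcal F_1'$. It gives $g=1$ and $\chi(\mathcal K_0)=-1$. Now (2.1) gives $\chi(\mathcal G_0)=0$, so Lemma 2.3 applies to $G$ as well. Taking determinants in the exact sequence and pulling back by $\pi$, we find
$$(\mathcal L_1')^{d}\cong(\mathcal L_1')^{d-l}\otimes\mathcal L_0^{l}.$$
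Thus $\xi-\infty_0$ is a torsion divisor class on a curve of genus one. This contradicts $\xi\notin C(\overline{\mathbb F}_q)$. ∎

### 2.3 The residues determine this module

The following argument is modeled on the uniqueness of minimal realizations of linear systems [Kal].

**Proposition 2.6.** *Some residue of $\psi$ is non-zero. Let $\tilde\psi$ be a Drinfeld module of rank $d$ over $k$ whose residues are $\tilde s_\gamma=cs_\gamma$ for one $c\in k^\times$ and all $\gamma$. Then $\tilde\psi\cong\psi$.*

*Proof.* Definition 2.1 makes sense for words in $\Phi$, and it is $k$-linear and continuous in each letter. So $\tilde s_\gamma=cs_\gamma$ for these words too. Let $\tilde D$ be the $\Phi$-module attached to $\tilde\psi$. Let $N\subset D\oplus\tilde D$ be the $\Phi$-submodule generated by $(1,1)$ and the pairs $(P_\gamma,\tilde P_\gamma)$ for all words in $\Phi$. It is stable under $P\mapsto P_-$, and $\operatorname{res}\tilde P=c\operatorname{res}P$ for all $(P,\tilde P)\in N$.

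By Lemma 2.4, the projection $N\to D$ is surjective. Taking $\tilde\psi=\psi$, this proves the first assertion. The same lemma, applied to $N\cap(D\oplus0)$, shows that $N\to\tilde D$ is injective. Since $D$ and $\tilde D$ have equal dimension, $N$ is the graph of an isomorphism $\alpha\colon D\to\tilde D$.

This isomorphism fixes $1$, commutes with $P\mapsto P_-$, and multiplies $\operatorname{res}$ by $c$. It therefore preserves $D_+$ and $D_{<i}$ for $i=-1,0,1$. Lemma 2.5 shows that $\alpha^{-1}\circ\tau\circ\alpha\circ\tau^{-1}$ is a scalar. Hence there is $b\in k^\times$ with $\alpha(\tau P)=b\tau b^{-1}\alpha(P)$ for all $P$. It follows that $\alpha(P)=bPb^{-1}$ on $D_+$, and so $\tilde\psi_a=\alpha(\psi_a)=b\psi_ab^{-1}$. ∎

### 2.4 Hypersurfaces and determinants

Fix a word $\gamma^0$ whose residue is non-zero for the module above, and write $s_0:=s_{\gamma^0}$. The quotient $M^d_I/\mathrm{GL}_d(A/I)$ is the coarse moduli space without level structure, and is independent of $I$.

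**Proposition 2.7.** *This coarse space has a smooth affine open subvariety $U$, of dimension $d-1$, such that:*

*(a) $M^d_I$ is finite étale over $U$ for every $I$, and $s_0$ vanishes nowhere on $U$;*

*(b) $k(U)$ is algebraic over the field generated over $\mathbb F_q$ by the regular functions $s_\gamma/s_0$.*

*Proof.* Fix a level $J$. The moduli scheme of rank $d$ and level $J$ over $\operatorname{Spec}A\setminus V(J)$ is smooth over $\mathbb F_q$ [Dr1, §5]. Take an irreducible component containing $\psi$ with some level structure, and let $\mathbf M$ be its open subset where $s_0\neq0$.

By Proposition 2.6, only finitely many points of $\mathbf M(k)$ give all the $s_\gamma/s_0$ the same values as $\psi$ does. Since $\mathbf M\otimes_{\mathbb F_q}k$ is noetherian, finitely many of these functions already have this property. They define a morphism from $\mathbf M$ to an affine space over $\mathbb F_q$ with a finite non-empty geometric fiber. This morphism is generically finite onto its image. As $k/F$ is algebraic, (b) holds for any open subvariety $U$ of the image of a component of $\mathbf M\otimes_Ak$.

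A Drinfeld module whose automorphism group is larger than $\mathbb F_q^\times$ comes from a module of smaller rank over a constant field extension of $A$. Such modules lie in a closed subset of dimension less than $d-1$. Away from it, $\mathrm{GL}_d(A/I)/\mathbb F_q^\times$ acts freely on $M^d_I$. Shrinking $U$ gives (a) and smoothness. The functions $s_\gamma/s_0$ are invariant, so they descend to $U$. ∎

Let $\mathcal R\subset\mathcal O(U)$ be the $\mathbb F_q$-span of the $s_\gamma/s_0$. It contains $1$.

**Corollary 2.8.** *Let $0\neq f\in\mathcal O(U)$. For some $m$ there is an $m\times m$ matrix $\Theta$ with entries in $\mathcal R$ such that its upper left $(m-1)\times(m-1)$ block is unipotent and $\det\Theta$ is a non-zero multiple of $f$.*

*Proof.* By Proposition 2.7, $f$ is a root of a polynomial over the ring $\mathbb F_q[\mathcal R]$ with non-zero constant term $\theta$. Then $f$ divides $\theta$.

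We express $\theta$ as a determinant as in [Val]. Write it as a sum of products $x_0\cdots x_j$ with $j\geq1$ and $x_i\in\mathcal R$. Such a product equals $\mathbf a(1-N)^{-1}\mathbf b$. Here $\mathbf a=(x_0,0,\dots,0)$ and $\mathbf b=(0,\dots,0,x_j)^{\mathsf T}$, and $N$ is the $j\times j$ matrix with superdiagonal $x_1,\dots,x_{j-1}$ and zeros elsewhere. Taking block sums writes $\theta$ in the same form. Then
$$\Theta=\begin{pmatrix}1-N&\mathbf b\\-\mathbf a&0\end{pmatrix}$$
has determinant $\theta$. ∎

## 3. The degeneration attached to a determinant

Fix $\Theta=(\theta_{ij})$ as in Corollary 2.8, and put $\theta:=\det\Theta$. Each $s_0\theta_{ij}$ is a finite sum of residues $s_\gamma$, since a scalar from $\mathbb F_q$ can be absorbed into the first letter of a word.

Form a directed graph with $m$ sources and $m$ sinks. For each word $\gamma$ in the sum for $(i,j)$, join the $i$-th source to the $j$-th sink by a path with new inner vertices, and label its successive edges by the letters of $\gamma$. Let $n_0$ be the number of vertices. Given $n\geq n_0$, add $n-n_0$ isolated vertices.

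Number the vertices from $1$ to $n$ so that every edge leads to a smaller number, the $j$-th sink has number $j$, and the $i$-th source has number $n-m+i$. Let $\gamma_{ij}\in F_\infty$ be the sum of the labels of the edges from $i$ to $j$.

Now let $\deg I\geq2g+2\delta$. Let $S$ be a connected component of the preimage of $U$ in $M^d_I$. Put $R:=\mathcal O(S)$ and $K:=k(S)$. From here on, $(\psi,\mu)$ denotes the universal module with level structure over $R$.

### 3.1 Additive polynomials

Let $\mathcal M:=\bigoplus_iK\{\tau\}z_i$ be the module of $\mathbb F_q$-linear polynomials in $K[z_1,\dots,z_n]$, and let $\mathcal M_R$ consist of those with coefficients in $R$. We view both inside the left vector space $\bigoplus_iDz_i$, which has the basis
$$\epsilon_i:=z_i-\sum_{j<i}\psi_{\gamma_{ij}}z_j.$$
Each $z_i$ is a $\psi(F_\infty)$-combination of the $\epsilon_j$. So Lemma 2.2 gives $\mathcal M\subset\bigoplus_iD_K\epsilon_i$.

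Choose $\mathbb Q$-linearly independent real numbers $\rho_i$ with
$$q<\rho_1,\dots,\rho_m<q^{5/4},\qquad q^{-1/4}<\rho_{n-m+1}<\dots<\rho_n<1,$$
and $1<\rho_i<q^{1/2}$ for all other $i$. Define the *size* of a vector by
$$\Bigl\|\sum_iP_i\epsilon_i\Bigr\|:=\max_i\,q^{\deg_\tau P_i}\rho_i .$$

**Proposition 3.1.** *(a) Every non-zero element of $\mathcal M$ has size greater than $1$.*

*(b) There are $x,y,h\in\mathcal M_R$ with*
$$y^q=\theta^qx+h\qquad\text{and}\qquad\|h-\tau\epsilon_n\|<q\rho_n.\tag{3.1}$$

*Proof.* Put $N_{ii}:=1$. For $i\neq j$, let $N_{ij}\in D_R\cap D_{<0}$ be the sum of the $P_\gamma$, where $\gamma$ runs through the words labeling the paths from $i$ to $j$. Then $N_{ij}=\sum_l(N_{il}\psi_{\gamma_{lj}})_-$ for $i\neq j$.

Put $y_i:=\sum_jN_{ij}\epsilon_j$. The coefficient of $z_j$ in $y_i$ is $N_{ij}-\sum_lN_{il}\psi_{\gamma_{lj}}$. It lies in $D_R$ and has no negative part, so it lies in $R\{\tau\}$. These coefficients form a unitriangular matrix. Hence the $y_i$ form a basis of $\mathcal M_R$.

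Put $\kappa:=P_{\gamma^0}$, so that $\operatorname{res}\kappa=s_0$. By construction, $N_{n-m+i,j}\equiv\theta_{ij}\kappa$ modulo $D_{<-1}$ for $1\leq i,j\leq m$. Therefore
$$y_{n-m+i}=\epsilon_{n-m+i}+\sum_{j\leq m}\theta_{ij}\kappa\epsilon_j+(\text{terms of size}<q^{-1/2}).\tag{3.2}$$

For (a), consider $\sum_iP_iy_i\neq0$ with $P_i\in K\{\tau\}$. Let $l$ be the largest degree of the $P_i$. If $P_j$ has degree $l$, so does the coefficient of $\epsilon_j$, and the size is at least $q^l\rho_j$. This proves the claim unless $l=0$ and only sources occur. In that case $\det\Theta\neq0$ and (3.2) show that the size is at least $\rho_j/q>1$ for some $j\leq m$.

For (b), subtract from the last row of $\Theta$ an $R$-linear combination of the other rows so as to obtain $(0,\dots,0,\theta)$. The same combination of the vectors (3.2) is an element
$$y=\theta\kappa\epsilon_m+\epsilon_n+(\text{terms of size}<\rho_n)$$
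of $\mathcal M_R$. We have $\tau\kappa\equiv s_0^q$ modulo $D_{<0}$, and $s_0^q\in R$ by Lemma 2.2. Since $m$ is a sink, $x:=s_0^q\epsilon_m=s_0^qz_m$ lies in $\mathcal M_R$. Moreover $\|\tau\kappa\epsilon_m-x\|\leq\rho_m/q<q\rho_n$. So $h:=\tau y-\theta^qx$ has the required property. ∎

### 3.2 The lattice and the valuation

Consider the $A$-modules
$$\Lambda':=\bigoplus_i\psi(A)z_i\subset\mathcal M_R,\qquad\Lambda:=\bigoplus_i\psi(I)z_i.$$
An element of $\Lambda'$ has the form $\sum_i\psi_{\alpha_i}\epsilon_i$ with $\alpha_i\in F_\infty$. Call $\max_i\deg\alpha_i$ its *height*. Only finitely many elements have height below a given bound. Since $d\geq2$ and $\rho_i/\rho_j<q^{3/2}$, an element of larger height has larger size.

Let $H$ be the least multiple of $\delta$ with $H\geq2g-1$. Call an element of $\Lambda'$ *short* if its height is at most $H+\delta$.

**Lemma 3.2.** *(a) A short element has smaller size than every non-zero element of $\Lambda$.*

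*(b) The short elements generate $\mathcal M_R$ over $R\{\tau\}$.*

*(c) There are a non-constant $a\in A$ and short elements $\omega_1,\dots,\omega_n$ with $\|\omega_i-\psi_a\epsilon_i\|<\|\psi_a\epsilon_i\|$.*

*Proof.* Let $\sum_i\psi_{a_i}z_i$ be a non-zero element of $\Lambda$, and let $i$ be maximal with $a_i\neq0$. Then $\alpha_i=a_i$, which has degree at least $\deg I>H+\delta$. This proves (a).

By Riemann–Roch, every element of $F_\infty$ is congruent modulo $A$ to one of degree at most $H$, and $A$ has an element of degree $H+\delta$. Given $a\in A$ and $i$, we can thus choose $a_{i-1},\dots,a_1\in A$ in turn so that $\psi_az_i+\sum_{j<i}\psi_{a_j}z_j$ has $\alpha_i=a$ and $\deg\alpha_j\leq H$ for $j\neq i$. Taking $a=1$ gives (b). Taking $\deg a=H+\delta$ gives (c). ∎

**Proposition 3.3.** *There is a real valuation $v$ of $K(z_1,\dots,z_n)$, trivial on $K$ and with residue field $K$, such that $v=-\|\cdot\|$ on $\mathcal M\setminus\{0\}$. Its value group $\Gamma$ satisfies $v(h)\notin p\Gamma$.*

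*Proof.* By Proposition 3.1(a) and Lemma 3.2(c), among the elements of $\mathcal M$ with size in $q^{\mathbb Z}\rho_i$ there is one of least size, say $f_i$. Since $\rho_n<1$, we can take $f_n=h$.

Two elements of $\mathcal M$ of equal size have leading terms proportional over $K$, because $\mathcal M\subset\bigoplus_iD_K\epsilon_i$. So the size of any non-zero element can be lowered by subtracting a $K$-multiple of some $\tau^jf_i$. By Proposition 3.1(a), this process ends at zero.

Hence the $f_i$ generate $\mathcal M$ over $K\{\tau\}$, and $K[z_1,\dots,z_n]=K[f_1,\dots,f_n]$. Let $v$ be the monomial valuation with $v(f_i)=-\|f_i\|$. These values are independent, so they form a basis of $\Gamma$ and the residue field is $K$. The elements $\tau^jf_i$ have distinct sizes, so $v=-\|\cdot\|$ on $\mathcal M\setminus\{0\}$. ∎

### 3.3 The Tate quotient

Let $L$ be the completion of $K(z_1,\dots,z_n)$ for $v$. Then $\Lambda\subset L$ is a discrete $A$-module of rank $n$ under $\psi$, and its non-zero elements have negative value. Put
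$$e(T):=bT\prod_{0\neq\omega\in\Lambda}(1-T/\omega),$$
where $b\in L$ is chosen so that $e(1)=1$. This series is entire and $\mathbb F_q$-linear, and it is congruent to $T$ modulo the maximal ideal of $v$.

As in [Dr1, §7], there is a Drinfeld module $\phi$ of rank $r:=d+n$ over $L$ with
$$\phi_a\circ e=e\circ\psi_a.$$
Indeed, for $a\neq0$, let $\phi_a$ be the polynomial with linear term $aT$ and simple zeros at the $q^{r\deg a}$ points of $e(\psi_a^{-1}\Lambda)$. The two sides are then entire functions with the same zeros and the same linear term. This argument does not require $v$ to be discrete.

The map $e$ identifies $\psi[I]\oplus\Lambda'/\Lambda$ with $\phi[I]$. Let $V'\subset(I^{-1}/A)^r$ be the sum of the first $d$ summands. Choose a level structure $\lambda$ on $\phi$ with $\lambda_w=e(\mu_w)$ for $w\in V'$.

**Lemma 3.4.** *(a) The coefficients of $\phi$ and the $\lambda_w$ with $w\in V'$ are integral for $v$. They reduce to the coefficients of $\psi$ and to $\mu_w$.*

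*(b) If $w\notin V'$, then $v(\lambda_w)<0$.*

*(c) Suppose that $\omega\neq0$ is short or has value zero. Then $v(e(\omega)-\omega)>v(\omega)$, and the formal inverse of $e$ converges at $e(\omega)$ to $\omega$.*

*Proof.* Part (a) follows from $e\equiv T$.

For (b), write $\lambda_w=e(z)$, where $z$ is the sum of a point of $\psi[I]$ and a non-zero element of $\Lambda'$ of least size in its coset modulo $\Lambda$. Then $v(z)<0$, and every factor $1-z/\omega$ has value at most zero.

For (c), Lemma 3.2(a) places $\omega$ in the largest open disc about zero that contains no other zero of $e$. On this disc the linear term of $e$ strictly dominates the other terms, which gives both assertions. ∎

**Corollary 3.5.** *The morphism $\operatorname{Spec}L\to M^r_I$ defined by $(\phi,\lambda)$ maps to a generic point.*

*Proof.* Let $K_1\subset L$ be the residue field of the image point. By Lemma 3.4(a), the pair $(\psi,\mu)$ is defined over the residue field of $v|_{K_1}$. Since $M^d_I$ is a fine moduli space, that residue field is $K$. The torsion points $e(\omega_1),\dots,e(\omega_n)\in K_1$ have independent values by Lemmas 3.2(c) and 3.4(c). Abhyankar's inequality gives
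$$\operatorname{trdeg}_kK_1\geq(d-1)+n=\dim M^r_I.\qquad∎$$

## 4. The boundary of a normal crossings model

We keep the notation of Section 3. Let $(Y,B)$ be a normal crossings model of $M^r_I$. By Corollary 3.5, the function field of a component of $Y$ embeds in $L$. We replace $Y$ by that component.

### 4.1 The stratum attached to the degeneration

**Lemma 4.1.** *Let $O$ be a normal noetherian domain containing $k$. Let $(\phi',\lambda')$ be a point of some $M^{r'}_I$ over $\operatorname{Quot}O$, with $\lambda'_{w_0}=1$ and $1/\lambda_w'\in O$ for all $w\neq0$. Then $\phi'$ has coefficients in $O$. If all these $\lambda_w'$ are units, then $(\phi',\lambda')\in M^{r'}_I(O)$.*

*Proof.* By normality we may assume that $O$ is a complete discrete valuation ring. After a finite extension, $\phi'$ is isomorphic to a module $\phi''$ with integral coefficients whose reduction $\overline\phi$ is a Drinfeld module [Dr1, Proposition 7.1].

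Any non-zero $a\in I$ is a unit in $O$. Hence the non-zero roots of $\phi_a''$ have absolute value at least $1$, and the integral roots reduce bijectively onto $\overline\phi[a]$. So the integral part of $\phi''[I]$ is isomorphic to $\overline\phi[I]\neq0$.

The least absolute value of a non-zero $I$-torsion point is thus $1$ for both $\phi'$ and $\phi''$. The isomorphism between them is therefore given by a unit. If all $I$-torsion points are integral, then $\overline\phi$ has rank $r'$. ∎

Let $\zeta\in Y$ be the center of $v$, and let $Z$ be its closure. The residue map of $v$ embeds $k(Z)$ in $K$.

**Proposition 4.2.** *(a) We have $k(Z)=K$, and $Z$ is a stratum of codimension $n$. The equations of the components of $B$ containing $Z$ have independent values.*

*(b) The domain of definition $Z'$ of the birational map $Z\dashrightarrow S$ is proper over $S$.*

*(c) For $Q\in Z'$, the coefficients of $\phi$ lie in $\mathcal O_{Y,Q}$.*

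*Proof.* Let $Q\in Z$. For $w\neq0,w_0$, both $\lambda_w$ and $\lambda_w-1=\lambda_{w-w_0}$ are units on $Y\setminus B$. By Lemma 1.1, one of $\lambda_w^{\pm1}$ lies in $\mathcal O_{Y,Q}$. If $w\notin V'$, it is $\lambda_w^{-1}$, by Lemma 3.4(b).

Suppose that $\mathcal O_{Z,Q}$ is dominated by a local ring $O$ with $R\subset O\subset K$. For $0\neq w\in V'$, the residue $\mu_w$ is a unit of $O$, so $\lambda_w$ is a unit of $\mathcal O_{Y,Q}$. Lemma 4.1 shows that $\phi$ has coefficients in $\mathcal O_{Y,Q}$. It follows that $\psi$ has coefficients in $\mathcal O_{Z,Q}$ and that the $\mu_w$ with $w\neq0$ are units there. We apply this observation three times.

First take $Q=\zeta$ and $O=K$. Then $(\psi,\mu)$ is defined over $k(Z)$, so $k(Z)=K$ and $Z$ has codimension $n$. Lemma 1.2, applied to the monomials $e(\omega_i)$, gives (a).

Next let $O$ be a valuation ring of $K$ containing $R$, and let $Q$ be its center on the smooth proper variety $Z$. By Lemma 4.1, the pair $(\psi,\mu)$ defines a morphism $\operatorname{Spec}\mathcal O_{Z,Q}\to M^d_I$. It sends $Q$ to the center of $O$, which lies in $S$. So $Q\in Z'$, and (b) follows from the valuative criterion.

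Finally, taking $O=\mathcal O_{Z,Q}$ gives (c). ∎

### 4.2 Key lemma

**Lemma 4.3 (Key Lemma).** *The function $\theta$ has no zero on $Z'\setminus B_Z$.*

*Proof.* Let $Q\in Z'\setminus B_Z$ be a closed point. Let $u_1,\dots,u_n$ be the equations of the components of $B$ through $Q$. They generate the ideal $(u)$ of $Z$. Let $\mathcal A$ be the closure in $L$ of $\mathcal O_{Y,Q}[1/u_1\cdots u_n]$. It contains all the $\lambda_w$.

***Claim 1.*** *Every non-zero $f\in\mathcal A$ has the form $cu^\alpha+f'$, with $c\in\mathcal O_{Y,Q}\setminus(u)$ and $v(f')>v(f)=v(u^\alpha)$. There are derivations $\partial_1,\dots,\partial_n$ of $\mathcal A$ such that $v(\partial_if-\alpha_if)>v(f)$ for every such $f$.*

Modulo any power of $(u)$, an element of $\mathcal O_{Y,Q}$ is a finite sum of terms $c_\alpha u^\alpha$ with distinct exponents and $c_\alpha\notin(u)$. Here $v(c_\alpha)=0$, and the values $v(u^\alpha)$ are distinct by Proposition 4.2(a). This gives the first assertion on a dense subring of $\mathcal A$, and hence on $\mathcal A$.

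Extend the $u_i$ to étale coordinates at $Q$, and put $\partial_i:=u_i\,\partial/\partial u_i$. Then
$$\partial_i(cu^\alpha)=(\alpha_ic+\partial_ic)u^\alpha,\qquad\partial_ic\in(u_i).$$
So $\partial_i$ does not lower values, extends continuously to $\mathcal A$, and satisfies the stated estimate. This proves Claim 1.

Write $\operatorname{lc}(f)\in\mathcal O_{Z,Q}$ for the image of $c$. It is the residue of $f/u^\alpha$, so it is well defined and multiplicative. If $\operatorname{lc}(f)$ is a unit, a geometric series shows that $f$ is invertible in $\mathcal A$.

***Claim 2.*** *The series $e$ and its formal inverse have coefficients in $\mathcal A$.*

We use [Dr1, Proposition 5.2], which says the following. Consider a polynomial in $\tau$ over an $\mathbb F_q$-algebra whose coefficient in some degree $N>0$ is a unit and whose higher coefficients are nilpotent. Then there is a unique polynomial $1+\sum_{j\geq1}c_j\tau^j$, with all $c_j$ nilpotent, that conjugates it to a polynomial of degree $N$.

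Let $\mathcal O_L$ be the valuation ring of $L$, and let $\mathfrak a=\{v>c\}$ for a real number $c>0$. By Proposition 4.2(c) and Lemma 3.4(a), the statement applies to $\phi_t$, with $N=d\deg t$, over both rings
$$(\mathcal A\cap\mathcal O_L)/(\mathcal A\cap\mathfrak a)\subset\mathcal O_L/\mathfrak a.$$
Over the larger ring, the conjugating polynomial is the reduction of $e^\circ(T):=e(T/b)$. By uniqueness, its coefficients lie in the smaller ring. Letting $c$ grow, we see that $e^\circ$ has coefficients in $\mathcal A$, and hence so does its inverse.

Now $b=(e^\circ)^{-1}(1)$ lies in $\mathcal A$, the series being convergent by Lemma 3.4(c). Also $\operatorname{lc}(b)=1$, so $b$ is a unit of $\mathcal A$. This proves Claim 2.

***Claim 3.*** *The ring $\mathcal A$ contains $R$ and $\mathcal M_R$, and $\operatorname{lc}(h)$ is a unit.*

By Claim 2 and Lemma 3.4(c), the ring $\mathcal A$ contains the coefficients of $\psi_a=e^{-1}\phi_ae$, the $\mu_w$, and all short elements. A non-zero element of $K\cap\mathcal A$ equals its own leading coefficient. So the top coefficients of the $\psi_a$ and the non-zero $\mu_w$, being units of $R\subset\mathcal O_{Z,Q}$, are invertible in $\mathcal A$.

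Thus $(\psi,\mu)$ is a point of $M^d_I(\mathcal A)$, and the image of $\mathcal O(M^d_I)$ in $K$ lies in $\mathcal A$. An element of $R$ is a fraction of two such functions, with denominator non-zero at the image of $Q$. That denominator is invertible in $\mathcal A$. Hence $R\subset\mathcal A$, and Lemma 3.2(b) gives $\mathcal M_R\subset\mathcal A$.

Let $a$ be as in Lemma 3.2(c), and let $\Delta\tau^l$ be the top term of $\psi_a$, so that $\Delta\in R^\times$. By (3.1), the elements $\omega_n$ and $\Delta h^{q^{l-1}}$ agree up to a term of larger value. So do $\omega_n$ and $e(\omega_n)$. The latter is one of the $\lambda_w$, and hence a monomial at $Q$. Therefore $\Delta\operatorname{lc}(h)^{q^{l-1}}$ is a unit. This proves Claim 3.

We can now conclude. Let $u^\alpha$ be the leading monomial of $h$. Since $v(h)\notin p\Gamma$, some $\alpha_i$ is prime to $p$. Applying $\partial_i$ to the identity (3.1) in $\mathcal A$ gives
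$$\partial_ih=-\theta^q\,\partial_ix.$$
By Claim 1, the left side is non-zero and has leading coefficient $\alpha_i\operatorname{lc}(h)$. Hence
$$\alpha_i\operatorname{lc}(h)=-\theta^q\operatorname{lc}(\partial_ix)\qquad\text{in }\mathcal O_{Z,Q}.$$
The left side is a unit by Claim 3. So $\theta(Q)\neq0$. ∎

### 4.3 Remainder of the proof

*Proof of the Main Theorem.* Choose a power $d$ of $q$ with $d\geq\dim X+3$, and let $U$ be as in Proposition 2.7. Let $f\in\mathcal O(U)$ be the function that Proposition 1.3 attaches to $X$. Choose $\Theta$ for $f$ by Corollary 2.8, and let $n_0$ be as in Section 3. None of these choices involves the level. Put $r_0:=d+n_0$.

Let $r\geq r_0$ and $\deg I\geq2g+2\delta$, and let $(Y,B)$ be a normal crossings model of $M^r_I$. Apply Section 3 with $n=r-d$. Proposition 4.2 gives a stratum $Z$, an open subset $Z'\subset Z$, and a proper birational morphism $Z'\to S$, where $S$ is finite étale over $U$.

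By the Key Lemma, $\theta$ has no zero on $Z'\setminus B_Z$, and hence neither does its factor $f$. Proposition 1.3 gives a stratum $W$ of $(Z,B_Z)$ that is a normal crossings model of $X$. It is also a stratum of $(Y,B)$, with the same induced divisor. ∎

## 5. Non-existence over $F$ and resolution of singularities

*Proof of Corollary 0.2.* Let $F''\subset k$ be the separable closure of $F'$. It is imperfect, so there is an elliptic curve $X$ over $k$ whose $j$-invariant does not lie in $F''$. Let $r_0$ be the integer given by the Main Theorem for $X$.

Suppose that $r\geq r_0$ and that $M^r_{A,I}$ has a normal crossings model over $F''$. Its strata are smooth and geometrically irreducible, because $F''$ is separably closed. By the Main Theorem, one of them becomes birational to $X$ over $k$. This stratum is a smooth proper curve of genus one over $F''$, so its $j$-invariant lies in $F''$. That is a contradiction. A model over $F'$ would give one over $F''$ by base change. ∎

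*Proof of Corollary 0.3.* The Main Theorem shows that (a) implies (b). Applying (c) to a compactification of each component of $M^r_I$ gives (a).

Assume (b), and let $X$ and $T$ be as in (c). By Chow's lemma and a blow-up, we may assume that $T$ is the support of an effective Cartier divisor and that $X\subset\mathbb P^N$ is projective and lies in no hyperplane. Let $(Y,B)$ be a normal crossings model of the complement in $X$ of $T$ and of the hyperplanes $x_i=0$ and $x_i=x_j$ for $i\neq j$.

By Lemma 1.1, the coordinates $x_i$ are totally ordered by divisibility at every point of $Y$. So $Y\setminus B\to X$ extends to a morphism $Y\to X$. The preimage of $T$ is a divisor contained in $B$, and hence has strict normal crossings. This proves (c).

Finally, let $X$ and $T$ be defined over $\overline{\mathbb F}_q$. Apply (c) to their base change to $k$, and spread the result out over a curve over $\overline{\mathbb F}_q$. A general closed fiber is a resolution of the required kind. ∎
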